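\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\let\le\leqslant
\let\ge\geqslant
\let\epsilon\varepsilon
\let\phi\varphi
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\fA}{\mathfrak A}
\newcommand{\As}{\mathfrak A_{\mathrm{sym}}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
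\newtheorem{definition}[proposition]{Definition}

\title[Accidental degeneracy and generic pair forces]{Absence of accidental degeneracy for $N$-body Schr\"odinger operators with generic pair forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for $N\ge3$ quantum particles in $\R^3$ interacting through central two-body forces, a generic change of the force law at arbitrarily short distances makes every discrete energy level an irreducible representation of the group of rotations, reflections and permutations of identical particles. This establishes Wigner's hypothesis of no accidental degeneracy within the class of pair interactions. Coulomb singularities are allowed, and for atoms and molecules it is enough to vary the electron--nucleus potential inside the nuclei. In the same setting we prove the von Neumann--Wigner non-crossing rule, for any number of parameters, and the generic algebraic independence of the levels. The main tool is a transfer principle: an analytic relation among eigenvalues which survives all pair perturbations also survives a large class of $N$-body perturbations.
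\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By theorems of Albert \cite{Alb} and Uhlenbeck \cite{Uhl}, the eigenvalues of a Laplace-type operator become simple after a generic change of the potential or of the metric; see \cite{CH} for a recent general treatment. When a compact group $G$ of symmetries is imposed, the most one can ask is that each eigenspace be an irreducible representation. Whether this happens for generic invariant metrics is a question of Guillemin and Yau \cite[Problem 42]{Yau}. After work of Zelditch \cite{Zel}, it was settled for finite groups by Morozov and Shelukhin \cite{MS}, who also treat invariant potentials. For groups of positive dimension there are both positive and negative results \cite{Sch,PR,CJLS,BM}, in which the metric or a connection is varied.

The question comes from quantum mechanics. Wigner's classification of spectra \cite{Wig} labels a level by its angular momentum, parity and permutation symmetry. It rests on the hypothesis that any further degeneracy is \emph{accidental}, meaning that a slight change of the forces would remove it. The non-crossing rule of von Neumann and Wigner \cite{vNW} predicts how many parameters must be tuned to produce such an accident.

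The closest earlier result we know is \cite[Theorem 3]{MS}. It gives $S_N$-irreducibility for a confined Coulomb gas perturbed by a generic permutation invariant function of all $3N$ coordinates. Such a perturbation is an $N$-body force, and it destroys the rotational symmetry. The Hamiltonians to which Wigner's hypothesis is applied have the form
\begin{equation}\label{eq:intro}
-\Delta+\sum_{i<j}V(|x_i-x_j|),
\end{equation}
and here only one function of one variable can be changed. For restricted classes of perturbations the hypothesis can fail. It fails for quantum graphs \cite{BL}, and there are linear families of Hermitian matrices without any symmetry all of whose eigenvalues are multiple \cite{Laf}.

We prove that it holds for \eqref{eq:intro}. Throughout, $N\ge3$ and the centre of mass is removed.

\begin{theorem}\label{th:identical}
Let $V\in C^\infty(0,\infty)$ be real with $V(|\cdot|)\in L^2(\R^3)+L^\infty(\R^3)$, and let $\epsilon>0$. For a residual set of smooth real functions $v$ supported in $[0,\epsilon]$, the eigenspace of every discrete eigenvalue of $-\Delta+\sum_{i<j}(V+v)(|x_i-x_j|)$ is an irreducible representation of $O(3)\times S_N$.
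\end{theorem}

When there are several species of particles, most of the forces may be left untouched.

\begin{theorem}\label{th:atoms}
Consider an atom, ion or molecule consisting of electrons and nuclei of finite mass, with Coulomb interactions. Add to the electron--nucleus potentials generic smooth radial terms supported at distances at most $\epsilon$, one for each species of nuclei. Then every discrete level is an irreducible representation of the product of $O(3)$ with the group of permutations of identical particles.
\end{theorem}

Such a term is the effect on an electron of a spherically symmetric redistribution of charge inside the nucleus. The theorem also applies to the discrete spectrum on the fermionic subspace. For an atom it then says that each level has a definite orbital angular momentum $L$ and electron spin $S$, and multiplicity exactly $(2L+1)(2S+1)$.

Our main result, Theorem \ref{th:main} below, contains both statements together with the non-crossing rule. For example, after a generic perturbation as in Theorem \ref{th:atoms}, two levels of an atom with the same symmetry never meet as the nuclear charge runs through $\R$.

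\medskip
\noindent\emph{Future directions.} Our results do not decide the question for any one given force law, such as that of exact point charges. They also do not cover eigenvalues embedded in the continuum of their own symmetry type, or spin-dependent forces.

\medskip
\noindent\emph{Methods of proof.} First order perturbation theory with pair potentials sees only the distributions of single distances, so it cannot be localized in configuration space. We use perturbation theory of all orders, with rapidly oscillating pair potentials. Their interaction produces effective potentials involving more and more particles. The analytic mechanism is that of homogenization \cite{BLP}, implemented in part by a Jastrow factor \cite{Jas}. The idea of producing many-body terms from two-body ones also underlies the perturbative gadgets of \cite{KKR}.

Once the problem is local, we differentiate quadratic relations among eigenfunctions and read off symbols. This is Wendl's approach to the Petri condition \cite{Wen,DW}, brought to the present subject in \cite{MS}; see \cite{CdV,GK} for the related transversality hypothesis of Arnold. Section \ref{sec:matrix} contains a matrix version of a step in F\"urst, Hekkelman and Leimbach \cite{FHL}, who prove generic independence of Laplace--Beltrami eigenvalues. The computation with harmonic polynomials in Section \ref{sec:petri} is a matrix version of the one in \cite[Section 7]{MS}.

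\subsection{Rigorous statements of main results}

Each particle belongs to a \textbf{species}, which determines its mass $m_i>0$. Let $\Gamma\subset S_N$ be the group of permutations preserving the species. The group $G:=O(3)\times\Gamma$ acts by isometries on
\[
X:=\Bigl\{x\in(\R^3)^N\colon\sum m_ix_i=0\Bigr\},\qquad |x|^2:=\sum m_i|x_i|^2 .
\]
We write $\Delta=\dv\nabla$ for the Laplacian of $X$. For a pair $e=\{i,j\}$ put $r_e:=|x_i-x_j|$. The \textbf{type} of $e$ is the unordered pair of the species of $i$ and $j$. An \textbf{interaction} is a sum $V=\sum_eV_e(r_e)$ over all pairs, where $V_e\in C^\infty(0,\infty)$ is real, depends only on the type of $e$, and satisfies $V_e(|\cdot|)\in L^2(\R^3)+L^\infty(\R^3)$. By Kato's theorem \cite{Kat51}, $-\Delta+V$ is self-adjoint on $H^2(X)$.

Declare some of the types \textbf{adjustable}. The pairs of these types form the edge set $\cE$ of a graph $\cG$ on the particles. We always assume:
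\begin{enumerate}[label=(A\arabic*)]
\item $\cG$ is connected;
\item if there are exactly two species, with equally many particles, and only the mixed type is adjustable, then the two masses differ.
\end{enumerate}
In the case excluded by (A2), exchanging the two species may be an additional symmetry, as it is for the positronium molecule.

Fix $\epsilon>0$. Let $\cP$ be the Fr\'echet space of tuples $v$ of real smooth functions on $\R$ supported in $[0,\epsilon]$, one for each adjustable type, and put $W_v:=\sum_{e\in\cE}v_e(r_e)$. Let $H$ be a $G$-equivariant self-adjoint operator, $E\in\R$, and $\rho$ an irreducible representation of $G$. If $E$ is not in the essential spectrum of $H$ on the $\rho$-isotypic component, let $k_\rho(H,E)$ be the multiplicity of $\rho$ in $\ker(H-E)$. Otherwise put $k_\rho(H,E):=0$.

\begin{theorem}\label{th:main}
Let $d\ge0$ and let $(V^\mu)_{\mu\in\R^d}$ be interactions such that the maps $\mu\mapsto V_e^\mu(|\cdot|)\in L^2+L^\infty$ are $C^1$. For a residual set of $v\in\cP$, the numbers $k_\rho=k_\rho(-\Delta+V^\mu+W_v,E)$ satisfy
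\[
\sum_\rho\frac{k_\rho(k_\rho+1)}2\le d+1\qquad\text{for all }\mu\in\R^d,\ E\in\R .
\]
\end{theorem}

The case $d=0$ gives Theorems \ref{th:identical} and \ref{th:atoms}. The statement about spin follows because, by Schur--Weyl duality, the permutation type of an electronic level determines its total spin. The case $d=1$ says that only levels of different symmetry can cross, and only two at a time. In general the bound is the parameter count of von Neumann and Wigner.

\begin{theorem}\label{th:indep}
Let $V$ be an interaction. For a residual set of $v\in\cP$, the points of the discrete spectrum of $-\Delta+V+W_v$ on any closed sum of isotypic components of $L^2(X)$ are algebraically independent over $\mathbb Q$.
\end{theorem}

\subsection{Outline of the proof}

We fix a small invariant neighbourhood $\Omega$ of the orbit of a suitable configuration $x^0$ and consider three complex spaces of perturbations:
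\begin{itemize}
\item $F_0$, the pair potentials $W_v$ with complex $v_e\in C_c^\infty(0,\epsilon)$;
\item $F_1:=C_c^\infty(\Omega)^G$, the invariant $N$-body potentials supported in $\Omega$;
\item $F_2\supset F_1$, the \emph{matrix potentials} supported in $\Omega$, which may also depend on the angular momentum in a frame attached to the configuration.
\end{itemize}
A \emph{spectral function} is, roughly, an analytic function of finitely many eigenvalues and of their response to finitely many fixed pair potentials. Precise definitions are in Section \ref{sec:spectral}.

\begin{theorem}[transfer principle]\label{th:transfer}
Let $f$ be a spectral function which vanishes on $F_0$. If $\Omega$ is small enough, then $f$ vanishes on $F_2$.
\end{theorem}

To pass from $F_0$ to $F_1$ we alternate two operations. Two opposite waves in the variable $r_e$ act like a change of mass in that variable. A wave in a neighbouring variable $r_{e'}$ turns this change of mass into a potential depending on both pairs. Walking around $\cG$ in this way, we obtain potentials concentrated near $Gx^0$. To pass from $F_1$ to $F_2$ we use the dependence of the centrifugal energy on the shape of the configuration.

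If a degeneracy had too small a codimension among pair potentials, some spectral function would vanish on $F_0$. By Theorem \ref{th:transfer} the codimension would be too small in $F_2$ as well, and there a local argument rules this out.

\subsection{Organization of the paper}

Sections \ref{sec:alg} and \ref{sec:an} contain the algebraic and analytic preliminaries. Theorem \ref{th:transfer} is proved in Sections \ref{sec:pair} and \ref{sec:matrix}. Theorems \ref{th:main} and \ref{th:indep} are deduced in Section \ref{sec:final}.

\section{Algebraic preliminaries}\label{sec:alg}

\subsection{Notation and conventions}

All pairings $\langle\cdot,\cdot\rangle$ are extended to complex vectors \emph{bilinearly}. The transpose $D^\top$ and the word ``symmetric'' refer to these pairings. For operators, $\{a,b\}:=ab+ba$.

Put $\partial_e:=\nabla r_e\cdot\nabla$. For $e=\{i,j\}$ the number $\kappa_e:=|\nabla r_e|^2=m_i^{-1}+m_j^{-1}$ is constant. If $e$ and $e'$ are disjoint, then $\nabla r_e\cdot\nabla r_{e'}=0$. If they are \textbf{adjacent}, that is, share exactly one particle $i$, this product is $m_i^{-1}$ times the cosine of the angle at $x_i$. For $e\ne e'$ the norms $|\nabla r_e\pm\nabla r_{e'}|$ are bounded away from zero, since some particle belongs to only one of the pairs.

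\subsection{The reference configuration}\label{sec:ref}

Fix $x^0\in X$ whose mutual distances are distinct and lie in $(0,\epsilon)$, whose points span a space of dimension $\min(3,N-1)$, and in which no two adjacent edges are perpendicular. In two mutually exclusive cases we impose a further open condition.
\begin{enumerate}[label=(R\arabic*)]
\item If $N=4$ and $\cG$ contains a triangle, then for some $\eta>0$ the sides of one such triangle are shorter than $\eta$, and the fourth particle is farther than $2\eta$ from the others.
\item In the situation of (A2), with masses $m'<m''$, some two edges meet at a particle of mass $m'$ at an angle whose cosine exceeds $m'/m''$.
\end{enumerate}

Choose disjoint open intervals $I_e\ni r_e(x^0)$, $e\in\cE$, with closures in $(0,\epsilon)$. Let $\widehat X$ be the set of $x$ for which there is a type preserving permutation $\pi=\pi_x$ of $\cE$ with $r_{\pi(e)}(x)\in I_e$ for all $e$. This set is open, bounded and $G$-invariant, and $\pi_x$ is unique and locally constant. On $\widehat X$ we have the $G$-invariant functions and vector fields
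\[
\hat r_e:=r_{\pi(e)},\qquad Y_e:=\nabla\hat r_e\cdot\nabla,\qquad c_{ee'}:=Y_e\hat r_{e'} .
\]
Fix a \textbf{tour}, by which we mean a sequence $e_0,e_1,\dots,e_p=e_0$ of successively adjacent edges of $\cG$ in which every two adjacent edges occur consecutively. Put
\[
w:=\prod_{i=1}^pc_{e_{i-1}e_i}^2 ,
\]
so that $w(x^0)>0$. Let $\mathcal A_0$ be the smallest algebra of functions on $\widehat X$ which contains all $\hat r_e$ and is stable under all $Y_e$. Let $\widehat X_0\subset\widehat X$ be the open set where $\pi_x$ is induced by an element of $\Gamma$. The next lemma recovers a configuration from unlabelled data, in the spirit of \cite{BK}.

\begin{lemma}\label{lem:recognize}
There is a finite tuple $\mathbf p$ of real elements of $\mathcal A_0$ which separates the $G$-orbits in $\widehat X_0$, and such that $w(x)\ne0$ and $\mathbf p(x)=\mathbf p(x^0)$ imply $x\in Gx^0$.
\end{lemma}

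\begin{proof}
Orient the edges and put $d_e:=x_i-x_j$. The derivation $r_e\partial_e$ sends $d_{e'}$ to a constant multiple of $d_e$, and the constant is nonzero exactly when $e\cap e'\ne\varnothing$. Hence, if $f_0,\dots,f_n$ is a shortest chain of adjacent edges from $f_0$ to $f_n$, then
\[
(r_{f_n}\partial_{f_n})\cdots(r_{f_1}\partial_{f_1})\,r_{f_0}^2
\]
is a nonzero multiple of $d_{f_n}\cdot d_{f_0}$. Let $\mathbf p$ consist of the corresponding elements of $\mathcal A_0$, one for each pair of edges, together with all $\hat r_e$ and $c_{ee'}$. Since $\cG$ is connected, the products $d_e\cdot d_{e'}$ determine $x$ up to $O(3)$. Every orbit in $\widehat X_0$ meets the set where $\pi$ is the identity, so the first claim follows.

Let $w(x)\ne0$ and $\mathbf p(x)=\mathbf p(x^0)$. It suffices to show that $x\in\widehat X_0$. Since $w(x)\neq0$, the permutation $\pi=\pi_x$ preserves adjacency. By Whitney's theorem \cite{Whi}, such a permutation of the edges of a connected graph with at least five vertices is induced by an automorphism $\varsigma$ of the graph. Inspection of the graphs on three and four vertices leaves one other possibility: $N=4$, $\cG$ contains a triangle, and $\pi$ takes every triangle to three edges with a common vertex. By (R1), all distances in $x$ would then be less than $2\eta$, while some $\hat r_e(x)=r_e(x^0)$ exceeds $2\eta$. So $\varsigma$ exists.

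Regard the species $[i]$ as basis vectors of a free abelian group and put $\delta_i:=[\varsigma(i)]-[i]$. As $\pi$ preserves types, $\delta_i+\delta_j=0$ for every edge $\{i,j\}$. If $\varsigma\notin\Gamma$, connectedness shows that there are exactly two species, that $\varsigma$ exchanges them, and that every edge is of mixed type. For the edges $e,e'$ of (R2) we then get $c_{ee'}(x)\le1/m''<c_{ee'}(x^0)$, a contradiction.
\end{proof}

\subsection{Shape space}\label{sec:shape}

We recall the separation of rotations \cite{Gui,LR}. Let $S$ be a small ball centred at $x^0$ in the affine normal space to the orbit. Put $\Omega:=G\cdot S$ and $\Omega_0:=SO(3)\cdot S$. Then $\Omega$ contains no collisions, $\Omega_0$ is one of its components, and $(y,g)\mapsto gy$ identifies $S\times SO(3)$ with $\Omega_0$. We give $S$ the quotient metric. For $N\ge4$ the stabilizer of $\Omega_0$ in $G$ is $SO(3)$. For $N=3$ it is $O(3)$. In that case we place $x^0$, and hence all $y\in S$, in the plane of the first two coordinates. Then $-1\in O(3)$ acts by $(y,g)\mapsto(y,g\jmath)$, where $\jmath=\diag(-1,-1,1)$.

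Given a finite set of angular momenta $l$, let $\mathbf E\subset L^2(SO(3))$ be the real span of the corresponding matrix coefficients. A function on $\Omega_0$ with these angular momenta is a map $S\to\mathbf E$. The standard left invariant vector fields $L_1,L_2,L_3$ are skew-symmetric on $\mathbf E$. By the Peter--Weyl theorem they generate the commutant $\bigoplus_lM_{2l+1}(\R)$ of the left translations.

Let $\fA$ be this algebra if $N\ge4$, and its subalgebra commuting with right translation by $\jmath$ if $N=3$. Thus $\fA$ is the commutant of the stabilizer of $\Omega_0$. It is a sum of full real matrix algebras with their usual transposition. In particular, writing $\As$ for its symmetric part,
\begin{equation}\label{eq:products}
\text{the products $ab$ with $a,b\in\As$ span $\fA$.}
\end{equation}

Lebesgue measure on $\Omega_0$ is the product of Haar measure and a smooth positive density $dy$ on $S$. Splitting the gradient into its parts normal and tangent to the orbits gives
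\[
-\Delta=\nabla^*\nabla+\Lambda,\qquad\Lambda(y)=-\sum_{i,j}(I(y)^{-1})_{ij}L_iL_j\in\As .
\]
Here $\nabla_Y$ is the derivative along the horizontal lift of a vector field $Y$ on $S$. It is a metric connection with coefficients in $\fA$, and $\nabla^*$ is its adjoint for $dy$. The inertia tensor is $I=\tr M-M$, where $M(x):=\sum m_ix_ix_i^\top$.

\begin{lemma}\label{lem:jordan}
For each $y\in S$, the space $\As$ is spanned by the elements
\[
\{q_1,\{q_2,\dots\{q_n,1\}\dots\}\},\qquad n\ge0,
\]
in which every $q_i$ has the form $(\nabla_Y^j\Lambda)(y)$ with $j\ge1$.
\end{lemma}

\begin{proof}
Let $\mathfrak q$ be the space of symmetric $3\times3$ matrices, required to commute with $\jmath$ if $N=3$. We first show that the derivatives in question span all $\sum q_{ij}L_iL_j$ with $q\in\mathfrak q$.

A vector $\dot x$ at $x$ is horizontal if and only if $\sum m_i\dot x_ix_i^\top$ is symmetric. Let $A$ be a symmetric endomorphism of the span of the $y_i$. On this span $M=M(y)$ is invertible, and we put $\dot x_i:=AM^{-1}y_i$. The line $y+t\dot x$ is horizontal for all $t$, and along it
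\[
M(t)=M+2tA+t^2AM^{-1}A .
\]
The covariant derivatives of $\Lambda$ along the projected curve are therefore given by the ordinary derivatives of $I(t)^{-1}$. Suppose that a linear form on $\mathfrak q$ kills all these derivatives at $t=0$. By analyticity, its value on $I^{-1}$ is constant as $M$ ranges over an open set of symmetric endomorphisms of the span. By homogeneity the constant is zero. If $N\ge4$, then $I^{-1}$ fills an open subset of $\mathfrak q$, so the form vanishes. If $N=3$, then $I^{-1}=\diag(M/\det M,1/\tr M)$ with $M$ of size two. The four entries are linearly independent functions, because $\tr M$ does not divide $\det M$. Again the form vanishes.

By averaging, $\As$ is the image of the space of elements of the enveloping algebra of $\mathfrak{so}(3)$ which are fixed by transposition, and by $\jmath$ if $N=3$. The leading term of such an element is a polynomial of even degree in $L_1,L_2,L_3$, invariant under $\jmath$ if $N=3$. It is therefore a sum of products of quadratic forms from $\mathfrak q$. The corresponding iterated anticommutators lie in the same space and have these products as leading terms. Induction on the degree finishes the proof.
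\end{proof}

\section{Analytic preliminaries}\label{sec:an}

\subsection{Spectral functions}\label{sec:spectral}

Let $H=-\Delta+V$ for an interaction $V$, and let $\cH\subset L^2(X;\C)$ be a finite sum of isotypic components. Put $\cH^1:=\cH\cap H^1(X)$ and let $\cH^{-1}$ be its dual. Let $\cQ$ be the Banach space of symmetric $G$-equivariant bounded operators $\cH^1\to\cH^{-1}$.

We define $\mathbf E$ using the angular momenta occurring in $\cH$. A differential operator on $S$ with compactly supported coefficients in $\fA\otimes\C$ extends equivariantly from $\Omega_0$ to $\Omega$, and so acts on $\cH$. This defines the space of \textbf{matrix potentials}
\[
F_2:=C_c^\infty(S;\As\otimes\C)\subset\cQ,
\]
whose scalar elements form $F_1$.

Let $\gamma$ be the boundary of a finite union of disjoint closed discs centred on $\R$. Assume that $\gamma$ lies in the resolvent set of $H|_\cH$ and that its Riesz projection has finite rank $\nu\ge1$. For small $Q\in\cQ$, the resolvent $(H+Q-z)^{-1}\colon\cH^{-1}\to\cH^1$, $z\in\gamma$, and the Riesz projection $P(Q)$ are holomorphic in $Q$ \cite{Kat}. So are the power sums
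\[
\sigma_j(Q):=\tr\bigl((H+Q)^jP(Q)\bigr),\qquad 1\le j\le\nu .
\]
Fix $W_1,\dots,W_n\in F_0$ which vanish near $Gx^0$, and a small closed polydisc centred at $0\in\C^n$; the case $n=0$ is allowed. Let $\boldsymbol\sigma(Q)$ be the map $t\mapsto(\sigma_j(Q+\sum t_iW_i))_j$. We regard it as an element of the Banach space of continuous maps from the polydisc to $\C^\nu$ which are holomorphic inside.

\begin{definition}
A \textbf{spectral function} is a function $f=\Phi\circ\boldsymbol\sigma$, where $\Phi$ is holomorphic near $\boldsymbol\sigma(0)$. We consider it on a small open ball $\cB\subset\cQ$ centred at $0$. It \textbf{vanishes on} a subspace $F$ if it vanishes on $F\cap\cB$.
\end{definition}

By Taylor expansion, $f$ vanishes on $F$ as soon as $f(sQ)=0$ for each $Q\in F$ and all small $s$. If $F$ is a complexification, real $Q$ and $s$ suffice. We always take $\Omega$ so small that $W_1,\dots,W_n$ vanish on it.

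For $Q\in\cB$ write $P=P(Q+\sum t_iW_i)$ and
\[
T:=H+Q+\sum t_iW_i-z,\qquad \Pi:=T^{-1}P,\qquad R:=T^{-1}(1-P).
\]
The operator $\Pi$ has finite rank, and $R$ is holomorphic in $z$ inside $\gamma$. For an operator $D\colon\cH^1\to\cH^{-1}$, which may depend holomorphically on $t$ and on $z$ inside and on $\gamma$, put
\begin{equation}\label{eq:omega}
\omega_Q(D):=d\Phi_{\boldsymbol\sigma(Q)}\Bigl(t\mapsto\Bigl(-\frac j{2\pi i}\oint_\gamma z^{j-1}\tr(\Pi D)\,dz\Bigr)_{j}\Bigr).
\end{equation}
Also put $|D|_Q:=\sup_{t,\,z\in\gamma}\|PDP\|$.

\begin{lemma}\label{lem:omega}
We have $df_Q(D)=\omega_Q(D)$ for $D\in\cQ$. Moreover:
\begin{enumerate}[label=(\alph*)]
\item $\omega_Q(D^\top)=\omega_Q(D)$;
\item $\omega_Q(aT)=0$ if $a$ is a scalar or matrix potential, polynomial in $z$;
\item if $W\in\cQ$ and $D\in\cQ[z]$, then the derivative of $Q\mapsto\omega_Q(D)$ in the direction $W$ equals $-2\omega_Q(DRW)+O(|D|_Q|W|_Q)$, locally uniformly in $Q$.
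\end{enumerate}
\end{lemma}

\begin{proof}
The first statement follows from $d\sigma_j(D)=j\tr((H+Q)^{j-1}PD)$. Part (a) holds because $\Pi$ is symmetric, and (b) because $T\Pi=P$ has no poles. For (c), we may replace $\Pi$ by $T^{-1}$ if the contour integrals are taken before the trace. The derivative of $T^{-1}$ is $-(\Pi+R)W(\Pi+R)$. The term $RWR$ integrates to zero, and the two mixed terms contribute equally by transposition. The term $\Pi W\Pi$ and the term containing $d^2\Phi$ are $O(|D|_Q|W|_Q)$.
\end{proof}

\subsection{Invisible operators}\label{sec:invisible}

Let $f$ vanish on a subspace $F\subset\cQ$. Suppose that $Q_0\in\cQ$ and $k\ge1$ satisfy
\begin{equation}\label{eq:orderk}
f(W+sQ_0)=O(s^k)\qquad\text{for every }W\in F\cap\cB .
\end{equation}
In this situation $Q$ stands for $W+sQ_0$, where $s$ lies in a small complex disc depending on $W$. We write $g\equiv0$ if a holomorphic function $g(s)$ is $O(s^k)$. By Cauchy's formula, this property passes to uniform limits and to the coefficients of uniform asymptotic expansions.

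\begin{definition}
An operator $D\in\cQ[s,z]$ is \textbf{invisible} if $\omega_Q(D)\equiv0$ for every $W\in F\cap\cB$.
\end{definition}

The invisible elements of $\cQ$ form a closed subspace. Differentiating \eqref{eq:orderk} in $W$ shows that it contains $F$. If $D$ is invisible and $W'\in F$, then the derivative in Lemma \ref{lem:omega}(c) in the direction $W'$ is $\equiv0$.

\begin{lemma}\label{lem:boot}
Let $F'\subset\cQ$ be a subspace. Suppose that $Q_0$ is invisible whenever $Q_0\in F'$ and $k$ satisfy \eqref{eq:orderk}. Then $f$ vanishes on $F'$.
\end{lemma}

\begin{proof}
Condition \eqref{eq:orderk} holds for $k=1$. If it holds for $k$, then $\frac d{ds}f(W+sQ_0)=\omega_Q(Q_0)=O(s^k)$, so it holds for $k+1$. Hence $f(sQ_0)=0$ for small $s$.
\end{proof}

\subsection{Oscillating functions}

Let $\theta$ be $r_e$, or $r_e\pm r_{e'}$ with $e\ne e'$. Let $u$ be supported where the distances involved lie in a fixed compact subset of $(0,\infty)$. As $|\tau|\to\infty$,
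\begin{gather}
\int e^{i\tau\theta}u=o(\tau^{-j})\quad\text{if }u\in W^{j,1}(X),\quad j=0,1,2,\label{eq:osc1}\\
\|e^{i\tau\theta}u\|_{H^{-1}}=o(1)\ \text{ if }u\in L^2,\qquad
\|e^{i\tau\theta}u\|_{H^{-1}}=o(\tau)\ \text{ if }u\in H^{-1}.\label{eq:osc2}
\end{gather}
Indeed, $\nabla\theta/|\nabla\theta|^2$ is bounded with all its derivatives on such a region. Integration by parts bounds the integral by $C|\tau|^{-j}\|u\|_{W^{j,1}}$ for every $j$. The two norms in \eqref{eq:osc2} are bounded by $\|u\|_{L^2}$ and $C|\tau|\|u\|_{H^{-1}}$. The claims hold for test functions, hence in general by density. They are uniform for $u$ in compact sets.

Inside $\Omega$ there is a complete expansion. Let $Q\in F_0+F_2$, and let $\phi\in C^\infty(S)$ be real without critical points. Put $\kappa:=|\nabla\phi|^2$ and $\cD:=2\nabla_{\nabla\phi}+\Delta\phi$, so that
\[
e^{-i\tau\phi}Te^{i\tau\phi}=\tau^2\kappa-i\tau\cD+T .
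\]
Define differential operators $C_j$ of order at most $j$ by
\begin{equation}\label{eq:Cj}
C_{-1}=0,\qquad C_0=\kappa^{-1},\qquad C_{j+1}=\kappa^{-1}(i\cD C_j-TC_{j-1}).
\end{equation}

\begin{lemma}\label{lem:wkb}
If $u\in\cH\cap C_c^\infty(\Omega)$, then $R(e^{i\tau\phi}u)\sim e^{i\tau\phi}\sum_{j\ge0}\tau^{-2-j}C_ju$ in $L^2$.
\end{lemma}

\begin{proof}
The sum $u_n$ of the terms with $j\le n$ satisfies $Tu_n=e^{i\tau\phi}u+O(\tau^{-n-1})$. Apply $R$ and use $RT=1-P$. The range of $P$ consists of functions smooth in $\Omega$, so $Pu_n=O(\tau^{-\infty})$.
\end{proof}

\subsection{Unique continuation}\label{sec:uc}

We use Aronszajn's theorem \cite{Aro}: a smooth vector-valued function on a connected Riemannian manifold is zero if it locally satisfies $|\Delta u|\le C(|u|+|\nabla u|)$ and vanishes to infinite order at a point.

It follows that for $Q\in F_0+F_2$, \emph{an eigenfunction $\psi\in\cH$ of $H+Q$ cannot vanish identically on $\Omega_0$}. Indeed, the complement of the collision set is connected, and off the support of the matrix potential the scalar theorem applies. If $\psi$ vanishes on an open part of a component of $\Omega$, then by analyticity of the elements of $\mathbf E$ it vanishes there over an open subset of $S$. By the vector-valued theorem it vanishes on the whole component.

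\section{From pair potentials to \texorpdfstring{$N$}{N}-body potentials}\label{sec:pair}

In this section $f$ vanishes on $F=F_0$, and $Q_0\in F_1$ and $k$ satisfy \eqref{eq:orderk}. In particular, $T$ is $-\Delta$ plus a scalar potential.

An \textbf{edge field} is a family $a=(a_e)_{e\in\cE}$ of smooth functions on $X$, bounded with all derivatives, such that $a_{ge}(gx)=a_e(x)$ for $g\in G$, and $a_e$ is supported where $r_e$ lies in a compact subset of $(0,\epsilon)$. It is \textbf{radial} if each $a_e$ is a function of $r_e$. It is \textbf{good} if $\sum_ea_e\chi_e$ is invisible for every radial $\chi$. Radial fields are good, and so are products of good fields with radial ones.

\subsection{Changing the mass}

\begin{lemma}\label{lem:mass}
If $a$ is good, then so is $(\partial_ea_e)_e$. Moreover, $\sum_e\partial_e^\top a_e\partial_e+U$ is invisible for some bounded invariant potential $U$.
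\end{lemma}

\begin{proof}
Let $b$ be the product of $a$ with any radial field, and let $\chi$ be radial with $\chi_e=1$ near $\supp b_e$. Then
\[
D_\tau:=\sum_eb_ee^{-i\tau r_e}\ \text{ is invisible},\qquad W_\tau:=\sum_e\chi_ee^{i\tau r_e}\in F_0 .
\]
The range of $P$ lies in $H^2$, and products of two $H^2$ functions lie in $W^{2,1}$. By \eqref{eq:osc1}, $|D_\tau|_Q$ and $|W_\tau|_Q$ are $o(\tau^{-2})$. Lemma \ref{lem:omega}(c) shows that $\omega_Q(D_\tau RW_\tau)\equiv0$ up to an error $o(\tau^{-4})$.

Put $\cD_e:=2\partial_e+\Delta r_e$. We claim that for $\psi,\psi'$ in the range of $P$,
\begin{equation}\label{eq:twowave}
\langle\psi',D_\tau RW_\tau\psi\rangle=\sum_e\Bigl\langle\psi',b_e\Bigl(\frac1{\tau^2\kappa_e}+\frac{i\cD_e}{\tau^3\kappa_e^2}-\frac{\kappa_eT+\cD_e^2}{\tau^4\kappa_e^3}\Bigr)\psi\Bigr\rangle+o(\tau^{-4}).
\end{equation}
To prove it, set
\[
u_{e0}:=\kappa_e^{-1}\chi_e\psi\in H^2,\quad u_{e1}:=i\kappa_e^{-1}\cD_eu_{e0}\in H^1,\quad u:=\sum_ee^{i\tau r_e}(\tau^{-2}u_{e0}+\tau^{-3}u_{e1}).
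\]
Then $u\in\cH^1$, and
\[
\eta:=W_\tau\psi-Tu=-\sum_ee^{i\tau r_e}\bigl(\tau^{-2}(T+\kappa_e^{-1}\cD_e^2)u_{e0}+\tau^{-3}Tu_{e1}\bigr)
\]
is $o(\tau^{-2})$ in $H^{-1}$ by \eqref{eq:osc2}. Define $u',\eta'$ in the same way, with $b,\psi',-\tau$ in place of $\chi,\psi,\tau$. Since $RT=1-P$, the left side of \eqref{eq:twowave} equals
\[
\langle D_\tau\psi',u\rangle+\langle u',\eta\rangle+\langle\eta',R\eta\rangle-\langle PD_\tau\psi',u\rangle-\langle Pu',\eta\rangle .
\]
The last three terms are $o(\tau^{-4})$, because $u$ and $u'$ are $O(\tau^{-2})$ in $L^2$.

The first two terms are double sums over edges, and their diagonal parts give the right side of \eqref{eq:twowave}. The off-diagonal parts carry a factor $e^{i\tau(r_e-r_{e'})}$. In $\langle D_\tau\psi',u\rangle$ this factor multiplies $\tau^{-2}$ times a function in $W^{2,1}$ and $\tau^{-3}$ times a function in $W^{1,1}$, so \eqref{eq:osc1} gives $o(\tau^{-4})$. In $\langle u',\eta\rangle$ we put this factor on the second argument. The first argument is then $O(\tau^{-2})$ in $H^1$, and the second is $o(\tau^{-2})$ in $H^{-1}$ by \eqref{eq:osc2}. This proves \eqref{eq:twowave}. The error is uniform in $s,t$ and $z\in\gamma$, since the range of $P$ has a basis depending continuously on $s,t$ in $H^2$.

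As $\Pi$ has finite rank, \eqref{eq:twowave} gives an expansion of $\omega_Q(D_\tau RW_\tau)$, and each of its three coefficients is $\equiv0$. The term with $T$ drops out by Lemma \ref{lem:omega}(b). By Lemma \ref{lem:omega}(a) we may pass to symmetric parts. Since $\cD_e^\top=-\cD_e$, we find that
\[
\sum_e\kappa_e^{-2}(\partial_eb_e)\qquad\text{and}\qquad\sum_e\kappa_e^{-3}\bigl(\cD_eb_e\cD_e+2(\partial_e^2b_e)\bigr)
\]
are invisible. The derivative $\partial_e$ preserves radial fields, so the first assertion follows from the Leibniz rule. For the second, take $b_e=-\kappa_e^3a_e/4$ and note that $\cD_eb_e\cD_e+4\partial_e^\top b_e\partial_e$ is a bounded potential.
\end{proof}

\subsection{Passing to an adjacent edge}

\begin{lemma}\label{lem:step}
If $a$ is good and $\chi$ is radial, then the edge field
\[
a'_{e'}:=\chi_{e'}\sum_ea_e\,(\nabla r_e\cdot\nabla r_{e'})^2
\]
is good.
\end{lemma}

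\begin{proof}
Let $D=\sum\partial_e^\top a_e\partial_e+U$ be the invisible operator of Lemma \ref{lem:mass}. Fix $W\in F_0\cap\cB$ and a real radial $\chi$. Put
\[
\xi_e:=\tau^{-1}\chi_e\cos\tau r_e,\qquad h:=\exp\sum_e\xi_e,\qquad W_\tau:=\sum_e\bigl(\Delta\xi_e+|\nabla\xi_e|^2\bigr)\in F_0 .
\]
We have $h\to1$ uniformly, and $\nabla\xi_e=-\chi_e\sin(\tau r_e)\nabla r_e+O(\tau^{-1})$. One integration by parts gives $\limsup\|W_\tau\|_\cQ\le C(\|\chi\|_\infty+\|\chi\|_\infty^2)$. So if $\chi$ is small, then $Q+W_\tau\in\cB$ for all large $\tau$ and all $s$ in a fixed disc, and $\omega_{Q+W_\tau}(D)\equiv0$.

Write $T=-\Delta+Z$. Direct computation gives
\[
h(T+W_\tau)h=-\dv h^2\nabla+h^2\Bigl(Z-\sum_{e\ne e'}\nabla\xi_e\cdot\nabla\xi_{e'}\Bigr).
\]
Up to $O(\tau^{-1})$, the last sum is a combination of the functions $e^{i\tau(\pm r_e\pm r_{e'})}$ with fixed smooth coefficients. Its norm as an operator $H^1\to H^{-1}$ is $O(\tau^{-1})$, since products of $H^1$ functions lie in $W^{1,1}$. As $|Z|$ is a bounded form on $H^1$, we conclude that $h(T+W_\tau)h\to T$ in norm, uniformly in $s,t,z$.

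Invert this operator and integrate against $-z^j/2\pi i$ over $\gamma$. Let $A_j:=(T+z)^jP$, and let $A_{j,\tau}$ be the same operator with $Q+W_\tau$ in place of $Q$. We obtain
\[
A_{j,\tau}=h\widetilde A_{j,\tau}h,\qquad\widetilde A_{j,\tau}\to A_j\ \text{ in norm as operators }\cH^{-1}\to\cH^1 .
\]
All these operators have rank at most $\nu$. Taking traces shows that $\boldsymbol\sigma(Q+W_\tau)\to\boldsymbol\sigma(Q)$.

Next, the operators $hDh$ are bounded in $\cQ$. For $\psi\in H^1$,
\[
\nabla(h\psi)=\nabla\psi-\psi\sum_{e'}\chi_{e'}\sin(\tau r_{e'})\nabla r_{e'}+o(1)\quad\text{in }L^2 .
\]
By \eqref{eq:osc1} with $j=0$, it follows that $hDh$ converges weakly to $D+U_\chi$, where
\[
U_\chi:=\tfrac12\sum_{e,e'}a_e\chi_{e'}^2(\nabla r_e\cdot\nabla r_{e'})^2 .
\]
Hence $\tr(A_{j,\tau}D)=\tr(\widetilde A_{j,\tau}\,hDh)\to\tr(A_j(D+U_\chi))$, uniformly in $s,t$. Therefore $\omega_{Q+W_\tau}(D)\to\omega_Q(D+U_\chi)$, and so $\omega_Q(U_\chi)\equiv0$. By homogeneity this holds for all real radial $\chi$. By polarization, $\chi^2$ may be replaced by the product of any two radial fields.
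\end{proof}

\subsection{Localization}

\begin{proposition}\label{pr:scalar}
If $\Omega$ is small enough, then a spectral function which vanishes on $F_0$ vanishes on $F_1$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:boot} it suffices to show that every $U\in F_1$ is invisible. The required size of $\Omega$ will not depend on $Q_0$ or $k$. Let $\cV$ be the space of those $a\in C_c^\infty(\widehat X)^G$ for which $a\prod_e\phi_e(\hat r_e)$ is invisible for all smooth functions $\phi_e$.

\textbf{Step 1: an element of $\cV$ which is nonzero at $x^0$.} For each term $e_i$ of the tour choose $\phi_i\in C_c^\infty(I_{e_i})$. Let $\chi^i$ be the radial field equal to $\phi_i(r_e)$ on the edges $e$ of the same type as $e_i$, and to zero on the others. Start with $\chi^0$ and apply Lemma \ref{lem:step} with $\chi^1,\dots,\chi^p$. We find that
\[
\sum_{f_0,\dots,f_p\in\cE}\ \prod_{i=0}^p\chi^i_{f_i}\prod_{i=1}^p(\nabla r_{f_{i-1}}\cdot\nabla r_{f_i})^2
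\]
is invisible. If a term is nonzero at $x$, then each of the $|\cE|$ disjoint intervals $I_e$ contains the length of an edge of the same type as $e$. By counting, $x\in\widehat X$ and $f_i=\pi_x(e_i)$. So the sum equals $w\prod_i\phi_i(\hat r_{e_i})$, a function compactly supported in $\widehat X$. Since the $\phi_i$ are arbitrary, it belongs to $\cV$. Fix such a function $a_0$ with $a_0(x^0)\ne0$.

\textbf{Step 2: multipliers of $\cV$.} Given $a\in C_c^\infty(\widehat X)^G$ and $e\in\cE$, form the edge field which at $x$ equals $a(x)$ on the edge $\pi_x(e)$ and vanishes on the others. Let $\cV_e$ be the space of those $a$ for which this field is good. Equivalently, $a\,\phi(\hat r_e)$ is invisible for all smooth $\phi$. Then $\cV\subset\cV_e$ and $\phi(\hat r_e)\cV_e\subset\cV_e$. Lemma \ref{lem:mass} gives $Y_e\cV_e\subset\cV_e$. Lemma \ref{lem:step}, with $\chi$ supported in $I_{e'}$, gives $c_{ee'}^2\cV_e\subset\cV_{e'}$.

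Going once around the tour, starting at $e$, we get $w\cV_e\subset\cV$. So $\cV$ is stable under the derivations $wY_e$ and under multiplication by $w$ and $\hat r_e$. The algebra
\[
\mathcal A:=\{q\in C^\infty(\widehat X)^G\colon q\cV\subset\cV\}
\]
thus contains $w$ and all $\hat r_e$, and by the Leibniz rule it is stable under all $wY_e$. The identity
\[
w^{m+2}Y_eq=w\cdot wY_e(w^mq)-m\,(w^mq)(wY_ew)
\]
now shows that for each $q\in\mathcal A_0$ we have $w^mq\in\mathcal A$ for large $m$. In particular, with $\mathbf p$ as in Lemma \ref{lem:recognize} and $m$ large, the product of $a_0$ with any polynomial in $\mathbf q:=(w,w^m\mathbf p)$ is invisible.

\textbf{Step 3: approximation.} By Lemma \ref{lem:recognize}, $\mathbf q$ separates the orbits in the open set $\mathcal U:=\{x\in\widehat X_0\colon a_0(x)\ne0\}$, and the compact set $\mathbf q(\supp a_0\setminus\mathcal U)$ does not contain $\mathbf q(x^0)$. Take $\Omega\subset\mathcal U$ so small that $\mathbf q(\Omega)$ is disjoint from this compact set. For $U\in F_1$ the function $U/a_0$, extended by zero, is constant on the fibres of $\mathbf q$ in $\supp a_0$. By compactness it is a continuous function of $\mathbf q$ there, hence a uniform limit of polynomials in $\mathbf q$. Thus $U$ is a uniform limit of invisible potentials.
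\end{proof}

\section{From scalar potentials to matrix potentials}\label{sec:matrix}

\begin{proposition}\label{pr:matrix}
Let $f$ vanish on $F=F_1$, and let $Q_0\in F_2$ and $k$ satisfy \eqref{eq:orderk}. Then every element of $F_2[z]$ is invisible.
\end{proposition}

\begin{proof}
Write $\Pi=\sum\Pi^{\alpha\beta}\psi_\beta\langle\psi_\alpha,\cdot\rangle$, where $(\psi_\alpha)$ is a basis of the range of $P$ and the matrix $\Pi^{\alpha\beta}$ is symmetric. Let $C$ be a differential operator on $S$ with coefficients in $\fA\otimes\C[s,z]$. For $y\in S$ define $[C](y)$ by formula \eqref{eq:omega}, with $\tr(\Pi D)$ replaced by
\[
\sum\Pi^{\alpha\beta}\langle\psi_\alpha(y),(C\psi_\beta)(y)\rangle_{\mathbf E}.
\]
Since $\Pi$ is equivariant, $\omega_Q(\chi C)$ is a fixed positive multiple of $\int_S\chi\,[C]\,dy$ for all $\chi\in C_c^\infty(S)$. Let $\cM$ be the set of $a\in C^\infty(S;\As\otimes\C)[s,z]$ such that $[a](y)\equiv0$ for all $y$ and all $W\in F_1\cap\cB$. Equivalently, $\chi a$ is invisible for all $\chi\in C_c^\infty(S)$. We have $1\in\cM$.

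\textbf{Step 1: two operations on $\cM$.} Let $a\in\cM$. Apply Lemma \ref{lem:omega}(c) to $D=\chi e^{-i\tau\phi}a$ and the direction $\kappa\chi'e^{i\tau\phi}\in F_1$, where $\phi,\kappa$ are as in Lemma \ref{lem:wkb} and $\chi'=1$ near $\supp\chi$. The error term is $O(\tau^{-\infty})$. The expansion of Lemma \ref{lem:wkb} is uniform in $s,t,z$, so $[aC_j\kappa]\equiv0$ for all $j$. We have
\[
C_1\kappa=i\kappa^{-1}\cD,\qquad C_2\kappa=-\kappa^{-1}(\cD\kappa^{-1}\cD+T),
\]
and $[aT]=0$ by Lemma \ref{lem:omega}(b). At a given point, $\nabla\phi$ can be any nonzero vector. We obtain successively
\[
[a\nabla_Y]\equiv0,\qquad[a\nabla_Y\nabla_Y]\equiv0\qquad\text{for all vector fields }Y\text{ on }S .
\]
Since the connection is metric, $Y[a]=[(\nabla_Ya)]+2[a\nabla_Y]$. Hence $\nabla_Ya\in\cM$.

Summing over an orthonormal frame gives $[a\nabla^*\nabla]\equiv0$. As the $W_i$ vanish on $\Omega$, we have there
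\[
T=\nabla^*\nabla+\Lambda'-z+(V+W),\qquad\Lambda':=\Lambda+sQ_0,
\]
where $V+W$ is scalar. So $[aT]=0$ gives $[a(\Lambda'-z)]\equiv0$. By symmetry, $\{\Lambda'-z,a\}\in\cM$.

\textbf{Step 2: these operations generate everything.} By the Leibniz rule, the set of $q$ with $\{q,\cM\}\subset\cM$ is stable under covariant derivatives. It therefore contains all $\nabla_Y^j\Lambda'$ with $j\ge1$, and the iterated anticommutators of these with $1$ lie in $\cM$. They do not involve $z$. By Lemma \ref{lem:jordan}, at any given $y$ finitely many of them form a basis of $\As\otimes\C$ for $s=0$, and hence for small $s$. Since $[a](y)$ depends linearly on $a(y)$, it follows that $\cM$ contains every $a$ which is independent of $z$.

The same argument shows that if $z^m\in\cM$, then $z^ma\in\cM$ for all such $a$. In that case
\[
z^{m+1}=z^m\Lambda'-\tfrac12\{\Lambda'-z,z^m\}\in\cM .
\]
Induction on $m$ completes the proof.
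\end{proof}

\begin{proof}[Proof of Theorem \ref{th:transfer}]
By Proposition \ref{pr:scalar}, $f$ vanishes on $F_1$. By Proposition \ref{pr:matrix} and Lemma \ref{lem:boot}, it vanishes on $F_2$.
\end{proof}

\section{Generic equivariant simplicity and the non-crossing rule}\label{sec:final}

All irreducible representations of $G$ are of real type. So if a real representation $K$ has multiplicities $k_\rho$, then its symmetric equivariant endomorphisms form a space $\Sym_G(K)$ of dimension $\sum k_\rho(k_\rho+1)/2$. Put $c(K):=\dim\Sym_G(K)-1$.

\subsection{The Petri condition for matrix potentials}\label{sec:petri}

\begin{proposition}\label{pr:petri}
Let $\gamma$ enclose a single eigenvalue of $H|_\cH$, with real eigenspace $K$. Let $W_1,\dots,W_m\in F_0$ be real. Let $t\colon\cB\to\C^m$ be holomorphic and real on real operators, with $t(0)=0$. Suppose that $H+Q+\sum t_i(Q)W_i$ has only one eigenvalue $\lambda(Q)$ inside $\gamma$ for all small real $Q\in F_2$. Then $m\ge c(K)$.
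\end{proposition}

\begin{proof}
Suppose that $m<c(K)$. Let $P$ be the projection onto the perturbed eigenspace and $P_0$ the projection onto $K$. The equivariant isometry $P(P_0PP_0)^{-1/2}$ takes an orthonormal basis of $K$ to a basis $\psi_\alpha(Q)$ of eigenfunctions, analytic in $Q$. For $B\in\Sym_G(K)$ write $B(D):=\sum B^{\alpha\beta}\langle\psi_\alpha,D\psi_\beta\rangle$.

\textbf{Step 1: a persistent relation.} The $m+1$ linear equations
\[
B(1)=B(W_1)=\dots=B(W_m)=0
\]
have a nonzero solution. Choose a small real $Q_1\in F_2$ at which their rank is maximal. For real $Q\in F_2$ near $Q_1$, Cramer's rule gives a nonzero real solution $B_Q$ which is analytic for the norm of $\cQ$. Differentiating the eigenvalue equation in a direction $D\in F_2$ gives $P(D+\sum dt_i(D)W_i-d\lambda(D))P=0$. Hence
\begin{equation}\label{eq:petri}
B_Q(D)=0\qquad\text{for all }D\in F_2 .
\end{equation}

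\textbf{Step 2: its derivative.} Differentiate \eqref{eq:petri} at $Q_1$ in a direction $W'\in F_2$, and put $B:=B_{Q_1}$. Here $T$ and $R$ are taken at $Q_1$, $t=t(Q_1)$ and $z=\lambda(Q_1)$. Up to an element of the eigenspace, the derivative of $\psi_\beta$ is $-R(W'+\sum dt_i(W')W_i)\psi_\beta$. So $B(DRW')$ is a combination of the numbers
\[
\langle\psi_\alpha,D\psi_\beta\rangle,\qquad\langle\psi_\alpha,DRW_i\psi_\beta\rangle
\]
with coefficients $O(\|W'\|_\cQ)$. By linearity this holds for complex $W'$ too.

Take $D=\chi e^{-i\tau\phi}a$ and $W'=\chi'e^{i\tau\phi}b$, with constant $a,b\in\As$ and $\chi'=1$ near $\supp\chi$. The functions $\psi_\alpha$ and $RW_i\psi_\beta$ are smooth in $\Omega$, so $B(DRW')=O(\tau^{-\infty})$. Fix $y'\in S$ and put
\[
\mathbf B(y):=\sum B^{\alpha\beta}\psi_\beta(y)\langle\psi_\alpha(y'),\cdot\rangle_{\mathbf E}.
\]
Since $B$ is equivariant, $\mathbf B(y)$ commutes with the stabilizer of $\Omega_0$, so it lies in $\fA$. As $\chi$ is arbitrary, Lemma \ref{lem:wkb} gives
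\begin{equation}\label{eq:jets}
\tr\bigl(a\,C_j(b\mathbf B)(y')\bigr)=0\qquad\text{for all }j\ge0 .
\end{equation}

\textbf{Step 3: the leading term.} Suppose that $\mathbf B$ vanishes to a finite order $j\ge0$ at $y'$. Let $h$ be its leading Taylor term, in coordinates orthonormal at $y'$. Since $T\mathbf B=0$, the $\fA$-valued polynomial $h$ is harmonic. Only the part of $C_j$ of order $j$ contributes to \eqref{eq:jets}. By \eqref{eq:Cj}, modulo multiples of the Laplacian, this part equals
\[
|\xi|^{-2j-2}(2i\,\xi\cdot\partial)^j,\qquad\xi:=\nabla\phi(y').
\]
Since $(\xi\cdot\partial)^jh=j!\,h(\xi)$, we get $\tr(ab\,h(\xi))=0$ for all $a,b\in\As$ and $\xi\ne0$. By \eqref{eq:products}, $h=0$, a contradiction.

So $\mathbf B$ vanishes to infinite order at $y'$, and by Aronszajn's theorem on all of $S$. As $y'$ was arbitrary, $\sum B^{\alpha\beta}\psi_\alpha\otimes\psi_\beta=0$ on $\Omega_0\times\Omega_0$. By Section \ref{sec:uc} the $\psi_\alpha$ are linearly independent on $\Omega_0$. Hence $B=0$, contrary to Step 1.
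\end{proof}

\subsection{Splitting the eigenvalues}

\begin{proof}[Proof of Theorem \ref{th:main}]
Fix a finite sum $\cH$ of isotypic components, a circle $\gamma$ with rational centre and radius, and a finite-dimensional real representation $K$ with $c:=c(K)>d$. Let $\mathcal O\subset\cP\times\R^d$ be the open set where $\gamma$ lies in the resolvent set of $-\Delta+V^\mu+W_v$ on $\cH$ and the Riesz projection has range isomorphic to $K\otimes\C$. Let $\mathcal Z\subset\mathcal O$ be the zero set of
\[
\delta:=\sigma_2-\sigma_1^2/\nu,\qquad\nu=\dim K .
\]
This is the set where $\gamma$ encloses only one eigenvalue. Every $(v,\mu)$ violating the theorem lies in one of these countably many sets $\mathcal Z$. So it suffices to show that $\mathcal Z$ has meagre projection to $\cP$.

Consider the real potentials $W_v$ for which all $v_e$ have compact support in $(0,\epsilon)\setminus\{r_{e'}(x^0)\colon e'\in\cE\}$. They vanish near $Gx^0$. Their span is dense in $F_0$ for the norm of $\cQ$, because $\|W_v\|_\cQ\le C\sum\|v_e(|\cdot|)\|_{L^2(\R^3)}$ by the Sobolev inequality. Choose a countable set $\mathcal W$ of them with dense span. Let $\mathcal R$ be the countable ring of $C^1$ functions on $\mathcal O$ generated over $\mathbb Q$ by the $\sigma_j$ and all their iterated derivatives along $\mathcal W$.

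\textbf{Step 1: each point of $\mathcal Z$ satisfies $c$ independent equations.} Let $\zeta\in\mathcal Z$. We claim that for $m=c$ there are $g_1,\dots,g_m\in\mathcal R$ and $W_1,\dots,W_m\in\mathcal W$ such that
\begin{equation}\label{eq:system}
g_1=\dots=g_m=0,\qquad\det(\partial_{W_i}g_l)\ne0
\end{equation}
at $\zeta$. Otherwise, take such a system with $m<c$ maximal; possibly $m=0$. For $W\in\mathcal W$ the Jacobian
\[
J_Wg:=\det\frac{\partial(g_1,\dots,g_m,g)}{\partial(W_1,\dots,W_m,W)}
\]
is a derivation of $\mathcal R$. By maximality, $g(\zeta)=0$ implies $J_Wg(\zeta)=0$. So all iterated derivatives of $\delta$ by the $J_W$ vanish at $\zeta$.

Restrict to the affine space through $\zeta$ spanned by a finite subset of $\mathcal W$ containing $W_1,\dots,W_m$. There all functions in $\mathcal R$ are analytic, \eqref{eq:system} defines an analytic manifold, and the $J_W$ span its tangent spaces. Hence $\delta$ vanishes on this manifold near $\zeta$.

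Now let $H$ be the operator at $\zeta$, and regard $\delta$ and the $g_l$ as holomorphic functions near $0\in\cQ$. Define $t(Q)\in\C^m$, with $t(0)=0$, by the equations $g_l(Q+\sum t_iW_i)=0$. Put
\[
f(Q):=\delta\Bigl(Q+\sum t_i(Q)W_i\Bigr).
\]
Extend the list $W_1,\dots,W_m$ by the finitely many other directions occurring in the $g_l$, and use the whole list to define $\boldsymbol\sigma$. The equations for $t$ are polynomial in the derivatives of the map $\boldsymbol\sigma(Q)$ at the point $(t,0)$. By the implicit function theorem, $t(Q)$ and $f(Q)$ are holomorphic functions of $\boldsymbol\sigma(Q)$. Thus $f$ is a spectral function.

We have shown that $f$ vanishes on the span of $\mathcal W$, and so by density on $F_0$. By Theorem \ref{th:transfer} it vanishes on $F_2$. Proposition \ref{pr:petri} now gives $m\ge c$, a contradiction.

\textbf{Step 2: the projection is meagre.} By Step 1, $\mathcal Z$ is covered by countably many sets of the form \eqref{eq:system} with $m=c$. Each of them is a countable union of closed subsets of $\cP\times\R^d$ on which $\mu$ is bounded, and these have closed projections to $\cP$. Over an affine subspace of $\cP$ with directions $W_1,\dots,W_c$, the set \eqref{eq:system} is a $C^1$ manifold of dimension $d<c$. Its projection has measure zero in that subspace. Hence the closed projections have empty interior.
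\end{proof}

\subsection{Algebraic independence}

\begin{proof}[Proof of Theorem \ref{th:indep}]
An algebraic relation involves finitely many eigenvalues, so it suffices to consider finite sums $\cH$ of isotypic components. Fix $\cH$ and circles $\gamma_1,\dots,\gamma_m$ with rational centres and radii, bounding disjoint closed discs. Let $\mathcal O\subset\cP$ be the open set where each $\gamma_i$ lies in the resolvent set and its Riesz projection $P_i$ has irreducible range. Let $\lambda_i(v)$ be the enclosed eigenvalue. By Theorem \ref{th:main} with $d=0$ and countability, it is enough to show that $p(\lambda_1,\dots,\lambda_m)$ cannot vanish on a nonempty open subset of $\mathcal O$ for a nonzero polynomial $p$.

Suppose that it does, and take $p$ of least degree. Let $H$ be the operator at any point of this subset, and put $\gamma:=\bigcup\gamma_i$. The power sums $\sigma_j$ determine the characteristic polynomial, and $\lambda_i$ is the mean of its roots inside $\gamma_i$. So $f:=p(\lambda_1,\dots,\lambda_m)$ is a spectral function with $n=0$, and it vanishes on $F_0$. By \eqref{eq:omega} there are constants $b_i$ with
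\[
\omega_0(D)=\sum_ib_i\tr\bigl(P_iD(\lambda_i)\bigr),\qquad D\in\cQ[z].
\]
Propositions \ref{pr:scalar} and \ref{pr:matrix}, the latter with $Q_0=0$ and $k=1$, show that $\omega_0$ vanishes on $F_1[z]$. By Lagrange interpolation, $b_i\tr(P_i\chi)=0$ for all $i$ and all $\chi\in F_1$. By Section \ref{sec:uc}, all $b_i$ vanish. Hence
\[
(\partial_ip)(\lambda_1,\dots,\lambda_m)=df_0(P_i)=\omega_0(P_i)=0
\]
at every point of the open subset. Since $p$ is not constant, this contradicts the minimality of its degree.
\end{proof}

\begin{thebibliography}{CJLS}
\bibitem[Alb]{Alb} J. H. Albert, \emph{Genericity of simple eigenvalues for elliptic PDE's}, Proc. Amer. Math. Soc. 48 (1975).
\bibitem[Aro]{Aro} N. Aronszajn, \emph{A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}, J. Math. Pures Appl. 36 (1957).
\bibitem[BLP]{BLP} A. Bensoussan, J.-L. Lions, G. Papanicolaou, \emph{Asymptotic analysis for periodic structures}, North-Holland, 1978.
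\bibitem[BL]{BL} G. Berkolaiko, W. Liu, \emph{Eigenspaces of symmetric graphs are not typically irreducible}, arXiv:1705.01653.
\bibitem[BK]{BK} M. Boutin, G. Kemper, \emph{On reconstructing $n$-point configurations from the distribution of distances or areas}, Adv. in Appl. Math. 32 (2004).
\bibitem[BM]{BM} G. C. Brito, M. A. M. Marrocos, \emph{On the generic simplicity of the spectrum for connection Laplacian and $G$-simplicity on principal bundles}, arXiv:2602.12884.
\bibitem[CH]{CH} M. Chatzakou, B. Helffer, \emph{Generic simplicity for self-adjoint operators under bounded potential perturbations}, arXiv:2605.31368.
\bibitem[CJLS]{CJLS} D. Cianci, C. Judge, S. Lin, C. Sutton, \emph{Spectral multiplicity and nodal sets for generic torus-invariant metrics}, arXiv:2207.14405.
\bibitem[CdV]{CdV} Y. Colin de Verdi\`ere, \emph{Sur une hypoth\`ese de transversalit\'e d'Arnold}, Comment. Math. Helv. 63 (1988).
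\bibitem[DW]{DW} A. Doan, T. Walpuski, \emph{Equivariant Brill--Noether theory for elliptic operators and superrigidity of $J$-holomorphic maps}, Forum Math. Sigma 11 (2023).
\bibitem[FHL]{FHL} O. F\"urst, E.-M. Hekkelman, M. Leimbach, \emph{Generic properties of the Laplace spectrum and eigenfunctions}, arXiv:2610.40859.
\bibitem[GK]{GK} J. Greilhuber, W. Kepplinger, \emph{On Arnold's transversality conjecture for the Laplace--Beltrami operator}, preprint, 2023.
\bibitem[Gui]{Gui} A. Guichardet, \emph{On rotation and vibration motions of molecules}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 40 (1984).
\bibitem[Jas]{Jas} R. Jastrow, \emph{Many-body problem with strong forces}, Phys. Rev. 98 (1955).
\bibitem[Ka1]{Kat51} T. Kato, \emph{Fundamental properties of Hamiltonian operators of Schr\"odinger type}, Trans. Amer. Math. Soc. 70 (1951).
\bibitem[Ka2]{Kat} T. Kato, \emph{Perturbation theory for linear operators}, Springer, 1966.
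\bibitem[KKR]{KKR} J. Kempe, A. Kitaev, O. Regev, \emph{The complexity of the local Hamiltonian problem}, SIAM J. Comput. 35 (2006).
\bibitem[Laf]{Laf} T. J. Laffey, \emph{A counterexample to Kippenhahn's conjecture on Hermitian pencils}, Linear Algebra Appl. 51 (1983).
\bibitem[LR]{LR} R. G. Littlejohn, M. Reinsch, \emph{Gauge fields in the separation of rotations and internal motions in the $n$-body problem}, Rev. Mod. Phys. 69 (1997).
\bibitem[MS]{MS} E. Morozov, E. Shelukhin, \emph{Generic equivariant simplicity of the spectrum of Laplace-type operators with finite symmetry}, arXiv:2611.15832.
\bibitem[vNW]{vNW} J. von Neumann, E. Wigner, \emph{\"Uber das Verhalten von Eigenwerten bei adiabatischen Prozessen}, Phys. Z. 30 (1929).
\bibitem[PR]{PR} D. Petrecca, M. R\"oser, \emph{Irreducibility of the Laplacian eigenspaces of some homogeneous spaces}, Math. Z. 291 (2019).
\bibitem[Sch]{Sch} D. Schueth, \emph{Generic irreducibility of Laplace eigenspaces on certain compact Lie groups}, arXiv:1602.04602.
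\bibitem[Uhl]{Uhl} K. Uhlenbeck, \emph{Generic properties of eigenfunctions}, Amer. J. Math. 98 (1976).
\bibitem[Wen]{Wen} C. Wendl, \emph{Transversality and super-rigidity for multiply covered holomorphic curves}, Ann. of Math. 198 (2023).
\bibitem[Whi]{Whi} H. Whitney, \emph{Congruent graphs and the connectivity of graphs}, Amer. J. Math. 54 (1932).
\bibitem[Wig]{Wig} E. P. Wigner, \emph{Group theory and its application to the quantum mechanics of atomic spectra}, Academic Press, 1959.
\bibitem[Yau]{Yau} S.-T. Yau, \emph{Open problems in geometry}, Proc. Sympos. Pure Math. 54, Part 1 (1993).
\bibitem[Zel]{Zel} S. Zelditch, \emph{On the generic spectrum of a Riemannian cover}, Ann. Inst. Fourier 40 (1990).
\end{thebibliography}

\end{document}
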